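\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cof}{\operatorname{cof}}
\renewcommand{\epsilon}{\varepsilon}

\title{Exponential tails and large deviations for typical Viana maps}
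\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that almost every partially hyperbolic surface endomorphism of class $C^r$, $2\le r<\infty$, in the sense of prevalence, has exponentially slow recurrence to its critical set. This proves, for almost every Viana map, a conjecture of Ara\'ujo and Pacifico which cannot hold for all of them. It follows that almost every Viana map has a Young tower with exponential tails, exponential decay of correlations against bounded observables, and exponential large deviations, even for the logarithm of the Jacobian. The main step is an inequality valid along all orbits, which extends a lemma of Denker, Przytycki and Urba\'nski to maps with a curve of critical points. For Viana maps this inequality is also necessary.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A smooth map that expands along typical orbits is expected to produce time averages that behave like sums of independent random variables. When there are critical points, the general theory needs orbits to approach the critical set $\cC$ slowly. Let $\Delta_\delta(z)=|\log\dist(z,\cC)|$ if $\dist(z,\cC)<\delta$, and $\Delta_\delta(z)=0$ otherwise, and write $S_n\varphi=\sum_{j<n}\varphi\circ f^j$. The rate of slow recurrence is measured by the volume of the \emph{tail sets} $\{S_n\Delta_\delta>\epsilon n\}$. Together with the analogous quantity for expansion, this volume governs the existence of physical measures \cite{ABV}, the decay of correlations \cite{ALP,Go}, and large deviations and escape rates \cite{AP}.

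Following \cite{Ar}, we say that $f$ has \emph{exponentially slow recurrence} if for each $\epsilon>0$ there is $\delta>0$ such that
\begin{equation}\label{eq:esr}
\limsup_{n\to\infty}\frac1n\log\Leb\{S_n\Delta_\delta>\epsilon n\}<0 .
\end{equation}
This hypothesis is what makes the conclusions of those works exponential. It has been checked for several classes of interval maps; see \cite[Section 2]{AP} and \cite{AST}.

In dimension two the basic examples are the maps of Viana \cite{Vi}, an open set of non-uniformly expanding maps with a circle of critical points. Each has a unique absolutely continuous invariant probability \cite{Al,AV}. The published bound for their tail sets is $e^{-c\sqrt n}$ \cite{Vi,AA}. It leads to stretched exponential estimates for correlations \cite{Go} and for large deviations \cite{AFLV,AF}. Exponential mixing was recently obtained for a different measure, that of maximal entropy \cite{DL}. Ara\'ujo and Pacifico conjectured in \cite[Subsection 2.4]{AP} that the tail sets of Viana maps decay exponentially.

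The difficulty is as follows. On an unstable curve, a passage at distance $e^{-t}$ from $\cC$ prescribes roughly the next $t$ iterates. No randomness is left to prevent further passages during that time. In dimension one there are finitely many critical orbits, and they can be kept away from $\cC$ by excluding parameters \cite{BC}. Here there is a continuum of critical orbits, and no perturbation prevents some of them from hitting $\cC$ again. We show that, for almost every map, the total depth of such returns is nevertheless at most linear in time, along every orbit.

\subsection{Statement of the results}

Let $M$ be the torus $\RR^2/\ZZ^2$ or a cylinder $\RR/\ZZ\times I$, with $I$ a compact interval. Fix an integer $r\ge2$. We consider $C^r$ maps $f$ from $M$ into its interior, and write
\[
J=\det Df,\qquad \cC=\{J=0\},\qquad \rho=\log^+\frac1{|J|},\qquad \rho_R=\rho\cdot1_{\{\rho\ge R\}} .
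\]
We call $f$ \emph{partially hyperbolic} if there is a continuous frame $P:M\to GL(2,\RR)$ such that, at each point, the entries of $P(f(z))^{-1}Df(z)P(z)$ satisfy
\begin{equation}\label{eq:ph}
|m_{11}|>|m_{12}|+\max\{1,|m_{21}|+|m_{22}|\}.
\end{equation}
Thus the \emph{unstable cones} $P(z)\{|v_2|\le|v_1|\}$ are strictly invariant and expanded. We assume nothing about the central direction or the critical set.

A property holds for \emph{almost every} partially hyperbolic $C^r$ map if, for each such map $f_0$, it holds with probability one for the small random perturbation $f_\omega$ of $f_0$ defined in Subsection~\ref{sec:probe}. The exceptional set is then shy in the sense of Hunt, Sauer and Yorke \cite{HSY}. In particular the property is $C^r$ dense.

\begin{maintheorem}\label{thm:A}
For almost every partially hyperbolic $C^r$ map $f$ there is $K_0$ such that
\begin{equation}\tag{R}\label{eq:R}
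\sum_{j=0}^{n-1}\min\{n,\rho(f^j(z))\}\le K_0\,n\qquad\text{for all $z\in M$ and $n\ge1$.}
\end{equation}
\end{maintheorem}

By monotone convergence, \eqref{eq:R} gives $\int\log|J|\,d\nu\ge-K_0$ for every invariant probability $\nu$. So the Lyapunov exponents of all invariant measures have a common lower bound.

\begin{maintheorem}\label{thm:B}
For almost every partially hyperbolic $C^r$ map there is $\tau>0$ such that
\begin{equation}\label{eq:moment}
\lim_{R\to\infty}\ \limsup_{n\to\infty}\frac1n\log\int e^{\tau S_n\rho_R}\,d\Leb=0 .
\end{equation}
In particular, almost every such map has exponentially slow recurrence.
\end{maintheorem}

The last assertion follows from Markov's inequality. Indeed $|J|\le C\dist(\cdot,\cC)$, so for any $R$ we have $\Delta_\delta\le2\rho_R$ when $\delta$ is small. Hence the tail hypothesis in the large deviation and escape rate results \cite[Corollaries C and E]{AP} is automatic for almost every map of this class.

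\subsection{Viana maps}

Let $a_0\in(1,2)$ be such that $0$ is strictly preperiodic for $x\mapsto a_0-x^2$. Let $I\subset(-2,2)$ be a compact interval which this map sends into its interior. For an integer $d\ge16$ and a small $\alpha>0$ put
\[
\hat f(\theta,x)=(d\theta,\ a_0+\alpha\sin2\pi\theta-x^2)\qquad\text{on }M=\RR/\ZZ\times I .
\]
A \emph{Viana map} is an element $f$ of a sufficiently small $C^3$ neighborhood $\cU$ of $\hat f$. We denote its absolutely continuous invariant probability by $\mu$.

\begin{maintheorem}\label{thm:C}
For a Viana map $f$ the following are equivalent:
\begin{enumerate}
\item[(a)] $f$ satisfies \eqref{eq:R} for some $K_0$;
\item[(b)] $f$ has exponentially slow recurrence;
\item[(c)] for $\varphi=\log|J|$ and every $\epsilon>0$,
\begin{equation}\label{eq:ld}
\limsup_{n\to\infty}\frac1n\log\Leb\Big\{\Big|\frac1nS_n\varphi-\int\varphi\,d\mu\Big|>\epsilon\Big\}<0 .
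\end{equation}
\end{enumerate}
If they hold, then $(f,\mu)$ is modeled by a Young tower with exponential tails, and \eqref{eq:ld} holds for every continuous $\varphi$. Moreover, for $\varphi$ H\"older and $\psi$ bounded and measurable, there are $C,c>0$ such that
\[
\Big|\int\varphi\cdot(\psi\circ f^n)\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|\le Ce^{-cn}\qquad\text{for all }n\ge1 .
\]
\end{maintheorem}

Theorems~\ref{thm:A} and~\ref{thm:C} give the following.

\begin{maincorollary}\label{cor:D}
For each finite $r\ge3$, all the properties in Theorem~\ref{thm:C} hold for almost every Viana map of class $C^r$.
\end{maincorollary}

The conjecture in \cite{AP} was stated for every map in $\cU$. In that form it fails, for an elementary reason given in Subsection~\ref{sec:fail}, so a set of exceptions is unavoidable.

\subsection{Comments and organization of the paper}

For rational maps of the sphere, an inequality like \eqref{eq:R} is due to Denker, Przytycki and Urba\'nski \cite{DPU}; see also \cite{Pr}. Their argument relies on the finiteness of the critical set.

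Our proof is probabilistic. Suppose that an orbit comes very close to $\cC$ right after a stretch of strong central contraction. Then its position is essentially determined by its itinerary, and for a given itinerary this event is exponentially unlikely. There are far too many itineraries to exclude all such events. Instead we charge each event to the entropy of the coding, revealing the perturbation one scale at a time. The entropy is finite and is shared by all scales, and this gives a linear bound. The remaining close passages are handled by a covering argument.

Several tools come from earlier work. Discretizing orbits to estimate the probability of a coincidence is a method of Kaloshin and Hunt \cite{KH}. Admissible curves are due to Viana \cite{Vi}. The no flat contact condition is due to Tsujii \cite{Ts}, who proved that it is typical in high regularity; we give a different proof, for $r\ge2$. The martingale argument along unstable curves is in the style of Dolgopyat \cite{Do}.

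Finite smoothness is used in an essential way, because we need bumps of width $\delta$ whose size is a power of $\delta$. We do not prove the corresponding statements for $C^\infty$ prevalence, or for almost every value of the two parameters of $\hat f$.

Section~\ref{sec:ex} contains examples, and Section~\ref{sec:prel} the preliminary material. Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C} are proved in Sections~\ref{sec:A}, \ref{sec:B} and~\ref{sec:C} respectively.

\section{Examples of application}\label{sec:ex}

\subsection{Skew products and their perturbations}

For $\hat f$ and $P=\operatorname{diag}(1,\alpha)$, the matrix in \eqref{eq:ph} has rows $(d,0)$ and $(2\pi\cos2\pi\theta,-2x)$. Since $16>2\pi+4$, Viana maps are partially hyperbolic.

More generally, consider a skew product over $\theta\mapsto d\theta$, $d\ge2$, and let $D_n(z)$ be the modulus of the fiber derivative of its $n$th iterate. Suppose that $D_N\le\sigma^N$ for some $N$ and some $\sigma<d$. Then \eqref{eq:ph} holds with $P=\operatorname{diag}\big(1,A/\sum_{n<N}\sigma^{-n}D_n\big)$ and $A$ large. This covers the Viana maps over a weakly expanding base studied in \cite{BST}, so Theorems~\ref{thm:A} and~\ref{thm:B} apply near those as well.

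\subsection{Exceptional Viana maps}\label{sec:fail}

The parameter $a_0$ is accumulated by parameters $a$ for which $0$ is periodic under $x\mapsto a-x^2$; see \cite{MS}. Replace $a_0$ by such an $a$ in $\hat f$. We get a Viana map for which $(0,0)$ is a periodic critical point. Along its orbit the left side of \eqref{eq:R} grows like $n^2$. By Theorem~\ref{thm:C}, this map does not have exponentially slow recurrence.

\section{Perturbations and unstable curves}\label{sec:prel}

We use the maximum norm for points, vectors and matrix entries, and write $|\Gamma|$ for the length of a curve $\Gamma$, counted with multiplicity.

\subsection{The random perturbation}\label{sec:probe}

Fix a smooth function $\Xi:\RR^2\to[0,1]$, equal to $1$ on $[-2,2]^2$ and supported in $(-3,3)^2$. An \emph{index} is a tuple $\iota=(q,\bar z,a,b)$. Here $q\ge3$ is an integer, called the \emph{level}; $\bar z$ is a point of the grid $2^{-q}\ZZ^2$ within distance $1$ of $M$, taken modulo the periods; and $a,b\in\{1,2\}$. There are at most $C4^q$ indices of level $q$. Set
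\[
\xi_\iota(z)=\Xi\big(2^q(z-\bar z)\big)\,(z-\bar z)_b\,e_a,\qquad
f_\omega=f_0+\kappa\sum_\iota2^{-qr}\omega_\iota\,\xi_\iota ,
\]
where the $\omega_\iota$ are independent and uniform on $[-1,1]$. Let $\PP$ be their joint law, and let $\cF_q$ be the $\sigma$-algebra generated by the coordinates of level less than $q$.

We have $\|\xi_\iota\|_{C^k}\le C2^{q(k-1)}$, and the supports at a given level have bounded overlap. So the terms of level $q$ add up to $O(2^{-q})$ in $C^r$ and to $O(2^{-qr})$ in $C^1$. In particular the $f_\omega$ form a compact family of $C^r$ maps.

The number $\kappa>0$ is only required to be so small that all $f_\omega$ map $M$ into its interior and satisfy \eqref{eq:ph} with the same frame. One value of $\kappa$ serves for all $f_0$ in a small ball. Since countable unions of shy sets are shy, this justifies the remark on shyness in the Introduction.

Unless otherwise stated, $C$ and $c$ are positive constants that depend only on $f_0$, $\kappa$, $r$ and $P$, and may change from line to line. We let $L\ge2$ be a Lipschitz constant for all $f_\omega$.

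If $|z-\bar z|\le2^{-q}$, then adding $h\xi_\iota$ to a map $f$ changes only the $(a,b)$ entry of $Df(z)$, and changes it by $h$. So
\begin{equation}\label{eq:cof}
J_{f+h\xi_\iota}(z)=J_f(z)+h\cof_{ab}Df(z).
\end{equation}
By \eqref{eq:ph}, some entry of $Df_\omega(z)$, hence some cofactor, has modulus at least a constant $c_0>0$. We say that $\iota$ \emph{fits} $f$ at $z$ if $|z-\bar z|\le2^{-q}$ and $|\cof_{ab}Df(z)|\ge c_0$. For every $\omega$ and $z$, each level contains an index that fits $f_\omega$ at $z$.

\subsection{Coding of orbits}

For $\lambda>1$, let $\cM$ be the set of matrices with entries bounded by a fixed constant and
\[
|m_{11}|\ge|m_{12}|+\lambda\max\{1,|m_{21}|+|m_{22}|\}.
\]
By compactness we can fix $\lambda$, the bound, and a small $\epsilon_0>0$ with the following property. Let $\bar D$ be an average of $Df_\omega$ over points within $2\epsilon_0$ of $z$, and let $|w-z|\le\epsilon_0$ and $|w'-f_\omega(z)|\le\epsilon_0$. Then $P(w')^{-1}\bar DP(w)\in\cM$.

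Fix a finite $(\epsilon_0/2)$-dense set $\cA\subset M$. A word $(w_j)$ in the alphabet $\cA$ \emph{codes} an orbit $(z_j)$ if $|z_j-w_j|\le\epsilon_0$ for all $j$. The next lemma will be applied to the difference of two orbits with the same code.

\begin{lemma}\label{le:linear}
Let $v_{j+1}=A_jv_j+\eta_j$ for $j_0\le j<j_1$, where $A_j\in\cM$, $|\eta_j|\le C\eta$ and $|v_{j_1}|\le C$. Let $y_j$ be the second coordinate of $v_j$, and put $\epsilon_j=\eta+\lambda^{j-j_1}$. Then
\[
|v_j|\le C(|y_j|+\epsilon_j)\qquad\text{and}\qquad|y_{j+1}|\le C|\det A_j|\,|y_j|+C\epsilon_j .
\]
\end{lemma}

\begin{proof}
Define covectors $\pi_j=(1,\vartheta_j)$ backwards by $\vartheta_{j_1}=0$ and $\pi_{j+1}A_j=g_j\pi_j$. If $|\vartheta_{j+1}|\le1$, then
\[
|g_j|=|m_{11}+\vartheta_{j+1}m_{21}|\ge|m_{12}|+|m_{22}|+\lambda-1 .
\]
So $|\vartheta_j|\le1$ and $|g_j|\ge\lambda-1$ for all $j$.

A matrix in $\cM$ maps the cone $\{|v_2|\le|v_1|\}$ into $\{|v_2|\le\lambda^{-1}|v_1|\}$, and expands the first coordinate there by at least $\lambda$. Hence, for $k>j$,
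\[
|g_j\cdots g_{k-1}|=|\pi_kA_{k-1}\cdots A_je_1|\ge(1-\lambda^{-1})\lambda^{k-j}.
\]
The numbers $u_j=\pi_jv_j$ satisfy $u_{j+1}=g_ju_j+\pi_{j+1}\eta_j$. Solving backwards gives $|u_j|\le C\epsilon_j$. The first coordinate of $v_j$ is $u_j-\vartheta_jy_j$, which proves the first bound. For the second, note that
\[
y_{j+1}=(m_{22}-m_{21}\vartheta_j)y_j+m_{21}u_j+O(\eta),\qquad m_{22}-m_{21}\vartheta_j=\frac{\det A_j}{g_j}.\qedhere
\]
\end{proof}

\subsection{Unstable curves}

A \emph{segment} is a straight segment in $M$, tangent to the unstable cones, of length at most $1$. An \emph{arc} is a connected piece of a forward iterate of a segment, regarded as a parametrized curve.

For a unit vector $v$ in an unstable cone, $\|Df^nv\|\ge c\lambda^n$ and $\|Df^n\|\le C\|Df^nv\|$. So the factor $|\det Df^n|/\|Df^nv\|^3$, by which curvature is multiplied, is at most $C\lambda^{-n}$. The following facts are standard consequences; see \cite[Section 3]{Ts}. Their constants are uniform in a $C^2$ neighborhood of $f$.

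\begin{itemize}
\item[(U1)] Arcs have curvature at most $C$.
\item[(U2)] Let $\beta$ be an arc with $|f^n\beta|\le1$, let $z\in\beta$, and let $0\le i\le j\le n$. Then $|f^i\beta|\le C\lambda^{i-j}|f^j\beta|$. Both $\|Df^{j-i}(f^i(z))\|$ and the expansion of $f^{j-i}$ along $f^i\beta$ at $f^i(z)$ are comparable to $|f^j\beta|/|f^i\beta|$.
\item[(U3)] A segment $\gamma$ with $|\gamma|\ge c$ has successively finer partitions $\cP_j$, $j\ge0$, into intervals $\beta$ with $c\le|f^j\beta|\le1$.
\end{itemize}
For (U3), whenever the image of an atom becomes longer than $1$, cut the atom into pieces whose images have length between $1/2$ and $1$. Conditional expectations on $\gamma$ will refer to normalized length.

\section{A bound along all orbits}\label{sec:A}

Here we prove Theorem~\ref{thm:A}.

\subsection{Resonances}

We choose four large integers, in the order $Q$, $K$, $\Theta$, $B$. The first two are given by Proposition~\ref{pr:one} below. The last two depend on $K$ and satisfy
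\[
\lambda^{-\Theta}\le e^{-2K},\qquad 2^{-B}\le e^{-2K},\qquad B\ge4(\Theta+1).
\]
For $\ell\ge1$, an \emph{$\ell$-resonance} is an orbit $(z_j)_{-\ell\le j\le\Theta\ell}$ such that
\[
\sum_{j=-\ell}^{-1}\rho(z_j)\ge K\ell\qquad\text{and}\qquad\rho(z_0)\ge2K\ell .
\]
Let $w=(w_j)_{-\ell\le j\le\Theta\ell}$ be a word. We define $E_\ell(w)$ to be the set of $\omega$ for which some $\tilde\omega$, equal to $\omega$ at all levels less than $BQ\ell$, has an $\ell$-resonance coded by $w$. This set is compact and belongs to $\cF_{BQ\ell}$.

\begin{proposition}\label{pr:one}
There is $Q$ such that, for all large $K$ and all $\ell$ and $w$,
\[
\PP\big(E_\ell(w)\mid\cF_{Q\ell}\big)\le e^{-K\ell/2}.
\]
\end{proposition}

\begin{proof}
In this proof the constants $C$ do not depend on $Q$ or $K$. Put $q=Q\ell$ and $P_j=P(w_j)$. We cover $E_\ell(w)$ by at most $Ce^{K\ell}4^q$ compact pieces by prescribing two data:
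\begin{itemize}
\item an interval of length $e^{-K\ell}$ containing the second coordinate of $P_{-\ell}^{-1}(z_{-\ell}-w_{-\ell})$;
\item an index $\iota$ of level $q$ that fits $f_{\tilde\omega}$ at $z_0$.
\end{itemize}
Let $\omega$ and $\omega'$ lie in the same piece and differ only in the coordinate $\iota$. Let $f=f_{\tilde\omega}$ and $f'=f_{\tilde\omega'}$ be the corresponding maps, with resonances $(z_j)$ and $(z_j')$. Then
\[
f'=f+h\xi_\iota+\zeta,\qquad h=\kappa2^{-qr}(\omega'_\iota-\omega_\iota),\qquad\|\zeta\|_{C^1}\le Ce^{-2K\ell}.
\]
So $\|f'-f\|_{C^0}\le C\eta$, where $\eta=|h|2^{-q}+e^{-2K\ell}$.

The vectors $v_j=P_j^{-1}(z_j'-z_j)$ satisfy the hypotheses of Lemma~\ref{le:linear} with $A_j=P_{j+1}^{-1}\bar D_jP_j$, where $\bar D_j$ is the average of $Df$ between $z_j$ and $z_j'$. We have $|y_{-\ell}|\le e^{-K\ell}$, and $\epsilon_j\le2\eta$ for $j\le0$ by the choice of $\Theta$. Using only that the determinants are bounded, the lemma gives
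\[
|v_j|\le C^\ell(e^{-K\ell}+\eta)\qquad\text{for }-\ell\le j\le0 .
\]
Next, $|\det A_j|\le C(e^{-\rho(z_j)}+|v_j|)$. Expanding the product and using the first condition on a resonance, we get
\[
\prod_{j=-\ell}^{-1}|\det A_j|\le C^\ell(e^{-K\ell}+\eta).
\]
A second application of the lemma now yields
\[
|v_0|\le C^\ell\big((e^{-K\ell}+\eta)e^{-K\ell}+\eta\big)\le C^\ell\eta .
\]

By \eqref{eq:cof},
\[
J_{f'}(z_0')-J_f(z_0)=h\cof_{ab}Df(z_0)+O\big(\|\zeta\|_{C^1}+|v_0|\big),
\]
and the left side has modulus at most $2e^{-2K\ell}$. Therefore
\[
|h|\le C_1^\ell\big(|h|2^{-Q\ell}+e^{-2K\ell}\big),
\]
with $C_1\ge1$ independent of $Q$ and $K$. Fix $Q\ge3$ with $2^Q\ge2C_1$. Then
\[
|\omega_\iota'-\omega_\iota|\le2\kappa^{-1}(2^{Qr}C_1)^\ell e^{-2K\ell}.
\]
By Fubini's theorem, the same number bounds the conditional probability of the piece. Summing over the pieces gives $C_2^\ell e^{-K\ell}$, with $C_2$ independent of $K$. This proves the proposition.
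\end{proof}

From now on $Q$, $K$, $\Theta$ and $B$ are fixed, with $K\ge4+2\log\#\cA$.

\subsection{Three close passages}

\begin{proposition}\label{pr:three}
There is $H$ such that, for almost every $\omega$ and all large $m$, no orbit $z_0,\dots,z_m$ of $f_\omega$ has $\rho(z_j)\ge Hm$ for three values of $j$.
\end{proposition}

\begin{proof}
Put $q=Q'm$. The integer $Q'$ will be large, and $H\ge3K$ is chosen after it. Suppose that $f=f_\omega$ has three such points $x_i=f^{n_i}(x_1)$, with $0=n_1<n_2<n_3\le m$. We bound the probability of this event in two cases.

\emph{Case 1: two of the points are within $5\cdot2^{-q}$ of each other.} Then there are $y$ and $1\le p\le m$ with $\rho(y)\ge Hm$ and $|f^p(y)-y|\le5\cdot2^{-q}$. If $Q'$ is large, then
\[
|f^j(y)-f^{j\bmod p}(y)|\le5jL^j2^{-q}\le e^{-3Km}\qquad\text{for }0\le j\le(\Theta+2)m .
\]
Let $n<2m$ be the least multiple of $p$ with $n\ge m$. For large $m$ we have $\rho\ge2Km$ at both $f^{n-p}(y)$ and $f^n(y)$. So $(f^{n+j}(y))_{-m\le j\le\Theta m}$ is an $m$-resonance, and it is coded by a word of period $p$. There are at most $m(\#\cA)^m$ such words. By Proposition~\ref{pr:one}, this case has probability at most $me^{-2m}$.

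\emph{Case 2: the mutual distances are at least $5\cdot2^{-q}$.} We cover the event by pieces, prescribing $n_2$ and $n_3$, a square of side $e^{-Hm}$ containing $x_1$, and indices $\iota_i$ of level $q$ that fit $f$ at $x_i$. These indices are distinct, and $\xi_{\iota_i}$ vanishes near $x_k$ for $k\ne i$.

Take two parameters in the same piece that differ only in these three coordinates. Their maps satisfy $f'=f+\sum_ih_i\xi_{\iota_i}$. With $h=\max|h_i|$, the corresponding points satisfy
\[
|x_i'-x_i|\le C^m(e^{-Hm}+h2^{-q}).
\]
Applying \eqref{eq:cof} at each $x_i$, we get $h\le C_3^m(e^{-Hm}+h2^{-q})$, with $C_3\ge1$ independent of $Q'$ and $H$. We require $2^{Q'}\ge2C_3$, so that $h\le2C_3^me^{-Hm}$.

Hence each piece has probability at most $(C_4^me^{-Hm})^3$, and there are at most $C_4^me^{2Hm}$ pieces, where $C_4$ does not depend on $H$. For large $H$ the total is at most $e^{-m}$.

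The Borel--Cantelli lemma concludes the proof.
\end{proof}

It follows that for almost every $\omega$ there is $t_0$ such that, for $t\ge t_0$ and along any orbit,
\begin{equation}\label{eq:mult}
\text{at most $2+4HN/t$ out of any $N$ consecutive times have $\rho\ge t$.}
\end{equation}
Summing \eqref{eq:mult} over dyadic values of $t$ would only give $n\log n$ on the right side of \eqref{eq:R}. The next step removes the logarithm.

\subsection{Summing over scales}

Put $\ell_s=B^s$, and fix $s_0\ge1$ such that $\ell_{s+1}\le e^{\ell_s}$ for $s\ge s_0$. An \emph{$s$-block} is a word of length $\ell_{s+1}$. Given $\omega$, an $s$-block is \emph{marked} if it has a subword $w$ with $\omega\in E_{\ell_s}(w)$. For a fixed $s$-block with $s\ge s_0$, this event belongs to $\cF_{Q\ell_{s+1}}$, and Proposition~\ref{pr:one} gives
\begin{equation}\label{eq:marked}
\PP\big(\text{marked}\mid\cF_{Q\ell_s}\big)\le\ell_{s+1}e^{-2\ell_s}\le e^{-\ell_s}.
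\end{equation}
An $S$-block $W$ splits into consecutive $s$-blocks for each $s\le S$. Let $m_s(W)$ be the number of these that are marked, and put
\[
G_S(W)=\sum_{s=s_0}^S\ell_s\,m_s(W).
\]

\begin{proposition}\label{pr:budget}
For almost every $\omega$ there is $C_\omega$ such that $G_S(W)\le C_\omega\ell_S$ for every $S\ge s_0$ and every $S$-block $W$.
\end{proposition}

\begin{proof}
Let $Y_S=\sum_We^{G_S(W)}$, where the sum is over all $S$-blocks. If $W$ is the concatenation of the $(S-1)$-blocks $W_1,\dots,W_B$, then
\[
G_S(W)=\sum_{i=1}^BG_{S-1}(W_i)+\ell_S\cdot1_{\{W\text{ is marked}\}}.
\]
The first sum is $\cF_{Q\ell_S}$-measurable. By \eqref{eq:marked}, the exponential of the last term has conditional expectation at most $2$. Therefore
\[
\EE\big(Y_S\mid\cF_{Q\ell_S}\big)\le2Y_{S-1}^B .
\]
By Markov's inequality and the Borel--Cantelli lemma, almost surely $Y_S\le S^2Y_{S-1}^B$ for all large $S$. For those $S$,
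\[
B^{-S}\log Y_S\le B^{-(S-1)}\log Y_{S-1}+2B^{-S}\log S .
\]
So $B^{-S}\log Y_S$ is bounded from above. Finally, $G_S(W)\le\log Y_S$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

Fix $\omega$ satisfying \eqref{eq:mult} and Proposition~\ref{pr:budget}. The constants $C$ may now depend on $\omega$. Choose $s_1\ge s_0$ with $2K\ell_{s_1}\ge t_0$. Fix $n$ and an orbit $(z_j)_{j\ge0}$, and put $\bar\rho_j=\min\{n,\rho(z_j)\}$.

We say that a time $0\le j<n$ has \emph{scale} $s\ge s_1$ if $2K\ell_s\le\bar\rho_j<2K\ell_{s+1}$. The times without a scale contribute at most $Cn$ to $\sum_j\bar\rho_j$. A time of scale $s$ contributes at most $C\ell_s$, and only scales with $\ell_s\le n$ occur. By \eqref{eq:mult},
\begin{equation}\label{eq:few}
\text{any $\ell_{s+1}$ consecutive times contain at most $C$ times of scale $s$.}
\end{equation}
We divide the times that have a scale into three classes.

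\emph{Early times.} These are the times $j$ of scale $s$ with $j<\ell_s$. By \eqref{eq:few} they contribute at most $C\sum_{\ell_s\le n}\ell_s\le Cn$.

\emph{Quiet times.} These are the times $j\ge\ell_s$ of scale $s$ such that
\[
\sum_{i\in I_j}\rho(z_i)<K\ell_s,\qquad\text{where }I_j=[j-\ell_s,j).
\]
Let $U\subset[0,n)$ be the union of the intervals $I_j$ over all quiet times. A minimal subcover of $U$ has multiplicity at most two, so $\sum_{i\in U}\rho(z_i)\le2Kn$. This bounds the contribution of the quiet times that lie in $U$.

If $j<j'$ are quiet and lie outside $U$, then $j\notin I_{j'}$, and so $I_j$ and $I_{j'}$ are disjoint. Hence the quiet times outside $U$ contribute at most $C\sum_j\#I_j\le Cn$.

\emph{Resonant times.} For each remaining time $j$, of scale $s$, the orbit over the window $[j-\ell_s,j+\Theta\ell_s]$ is an $\ell_s$-resonance. Let $R_s$ be the number of such times of scale $s$. Let $S\ge s_1$ be minimal with $\ell_S\ge n$, so that $\ell_S\le Cn$.

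Code the orbit by an infinite word. For $0\le i<\ell_{S+1}$, let $W^i$ be the $(S+1)$-block formed by $i$ arbitrary letters followed by the beginning of this word. Each $W^i$ contains all the windows. A window of scale $s$ has at most $\ell_{s+1}/2$ letters, and $\ell_{s+1}$ divides $\ell_{S+1}$. So for at least half of the values of $i$, the window lies inside one of the $s$-blocks of $W^i$, which is then marked. By \eqref{eq:few}, each $s$-block receives at most $C$ windows of scale $s$. Averaging over $i$, we obtain
\[
\sum_s\ell_sR_s\le C\max_iG_{S+1}(W^i)\le Cn .
\]
So the resonant times also contribute at most $Cn$, and \eqref{eq:R} is proved.\qed

\section{Exponentially slow recurrence}\label{sec:B}

Following \cite{Ts}, we say that $f$ has \emph{no flat contact along a segment $\gamma$}, with constants $C_*,c_*>0$, if
\begin{equation}\label{eq:nfc}
|\{z\in\Gamma:\rho(z)\ge t\}|\le C_*e^{-c_*t}
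\end{equation}
for every $t\ge0$ and every arc $\Gamma\subset f^j\gamma$ with $j\ge0$ and $|\Gamma|\le1$.

\subsection{Typical maps have no flat contact}

\begin{proposition}\label{pr:nfc}
For almost every $\omega$, the map $f_\omega$ has no flat contact along any segment, with constants independent of the segment.
\end{proposition}

\begin{proof}
Put $\epsilon=1/(8r+24)$, and let $t$ be a large integer. Let $\delta=2^{-q}$ be comparable to $e^{-2\epsilon t}$, and let $T$ be the least integer with $\lambda^{-T}\le e^{-2t}$. A large integer $k$, independent of $t$, is chosen in Step 1.

\emph{Step 1: an unlikely event.} A \emph{progression} is a tuple
\[
(y+n_1v,\dots,y+n_kv)\in M^k,
\]
where $y\in M$, $|v|\le1$ and the $n_a$ are integers in $[0,1/\delta]$. By discretizing $y$ and $v$, we find a set $\cX_t$ of progressions that is $e^{-t}L^{-T}$-dense among all progressions and has at most $(2/\delta)^ke^{C_5t}$ elements. Here $C_5$ does not depend on $k$.

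We call a tuple $(x_1,\dots,x_k)$ \emph{bad at time $i\le T$} for $f=f_\omega$ if, for every $a$,
\[
\rho(f^i(x_a))\ge t/2\quad\text{and}\quad|f^i(x_a)-f^{i'}(x_b)|\ge5\delta\quad\text{whenever }0\le i'\le i,\ (i',b)\ne(i,a).
\]
Fix the tuple and $i$. Prescribe indices $\iota_a$ of level $q$ that fit $f$ at $f^i(x_a)$, in one of $(C\delta^{-2})^k$ ways, and freeze all other coordinates of $\omega$.

Suppose that the resulting $k$-dimensional slice contains a bad parameter with these indices. For this parameter, $\xi_{\iota_a}$ vanishes near every point $f^{i'}(x_b)$ with $i'\le i$ other than $f^i(x_a)$. So the $k$ orbits are constant on the slice up to time $i$. By \eqref{eq:cof}, $J(f^i(x_a))$ is then an affine function of $\omega_{\iota_a}$ alone, with slope at least $c\delta^r$ in modulus.

Hence the tuple is bad at time $i$ with probability at most $(C\delta^{-r-2}e^{-t/2})^k$. Since $\delta^{-r-3}\le Ce^{t/4}$, the probability that $\cX_t$ contains a bad tuple is at most
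\[
(T+1)\,e^{C_5t}\,(Ce^{-t/4})^k .
\]
This is summable in $t$ if $k>4C_5$. Fix $\omega$ such that $f=f_\omega$ satisfies \eqref{eq:R} and $\cX_t$ has no bad tuple for large $t$.

It suffices to show that, for large $t$, the set $Z=\{z\in\Gamma:\rho(z)\ge t\}$ has length less than $e^{-\epsilon t}$ for every arc $\Gamma\subset f^j\gamma$ with $|\Gamma|\le1$. Suppose not.

\emph{Step 2: selecting $k$ points.} Put $i=\min\{j,T\}$ and write $\Gamma=f^i\beta$, where $\beta\subset f^{j-i}\gamma$ is parametrized by length. Put $\sigma=\delta|\beta|/|\Gamma|$. By (U2) and averaging over $u\in[0,\sigma)$, there is $u$ such that at least $ce^{-\epsilon t}/\delta\ge ce^{\epsilon t}$ of the points $\beta(u+n\sigma)$ are mapped into $Z$ by $f^i$. We call these points \emph{candidates}. Their images are $c\delta$-separated along $\Gamma$.

By (U1), $\Gamma$ splits into at most $C$ subarcs on each of which the distance between two points is at least half their distance along $\Gamma$. So a ball of radius $6\delta$ contains the images of at most $C$ candidates.

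We discard every candidate $x$ with $|f^i(x)-f^{i-p}(x)|\le6\delta$ for some $1\le p\le i$. To count them, choose $p_0$ such that $f^p$ expands arcs by at least $4$ for $p>p_0$. Fix $p>p_0$, and take two such candidates whose images lie in the same subarc, at distance $s$ along it. Then $s/2\le12\delta+s/4$. So at most $C$ candidates are discarded for each such $p$. For $p\le p_0$ none is discarded if $t$ is large. Otherwise, letting $t\to\infty$, we would find a periodic critical point, which \eqref{eq:R} forbids.

Thus at least $ce^{\epsilon t}-CT$ candidates remain. Draw an arrow from $x$ to $x'\ne x$ if $|f^i(x')-f^{i'}(x)|\le6\delta$ for some $i'\le i$. At most $CT$ arrows leave each candidate, so some set containing a proportion $1/(2CT+1)$ of the remaining candidates has no arrow between its members. For large $t$ we obtain $k$ candidates $x_a=\beta(u+n_a\sigma)$ with
\[
|f^i(x_a)-f^{i'}(x_b)|>6\delta\qquad\text{for }i'\le i,\ (i',b)\ne(i,a).
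\]

\emph{Step 3: approximation by a progression.} Put $x_a^*=\beta(u)+n_a\sigma\beta'(u)$. If $j\le T$, then $\beta$ is straight and $x_a^*=x_a$.

If $j>T$, then $|\beta|\le Ce^{-2t}$ and $|x_a^*-x_a|\le C|\beta|^2$. Also $x_a^*\in M$, because $\beta\subset f(M)$. Let $\nu_m=|f^m(x_a^*)-f^m(x_a)|/|f^m\beta|$. Taylor's formula and (U2) give
\[
\nu_m\le C\nu_0+C\sum_{l<m}|f^l\beta|\,\nu_l^2\qquad\text{for }m\le i .
\]
Since $\sum_{l\le i}|f^l\beta|\le C$ and $\nu_0\le Ce^{-2t}$, induction shows that $\nu_m\le Ce^{-2t}$ for all $m\le i$.

In both cases $(x_a^*)$ is a progression. So some element of $\cX_t$ has its $k$ orbits within $2e^{-t}$ of those of the $x_a$ up to time $i$. For large $t$ this element is bad at time $i$, a contradiction.
\end{proof}

\subsection{Exponential moments}

\begin{proposition}\label{pr:moment}
Suppose that a partially hyperbolic map $f$ satisfies \eqref{eq:R} and has no flat contact along a segment $\gamma$ with $|\gamma|\ge c$. Then there are $\tau,C>0$ such that, for all large integers $R$ and all $n$,
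\[
\int_\gamma e^{\tau S_n\rho_R}\le\big(1+Ce^{-c_*R/2}\big)^n .
\]
The constants depend on $\gamma$ only through $C_*$, $c_*$ and the lower bound for $|\gamma|$.
\end{proposition}

\begin{proof}
Fix an integer $D\ge2$ with $\lambda^{-D}\le e^{-2}$. For an integer $t\ge R$, let $V(j,t)$ be the union of the atoms of $\cP_{j+Dt}$ that contain a point with $\rho\circ f^j\ge t$. By (U2), if $R$ is large then $J\circ f^j$ varies by at most $e^{-t}$ on each such atom. So $\rho\circ f^j\ge t-1$ on $V(j,t)$. By \eqref{eq:nfc}, (U2) and (U3),
\begin{equation}\label{eq:cond}
\EE\big(1_{V(j,t)}\mid\cP_j\big)\le Ce^{-c_*t}.
\end{equation}

Almost every $z\in\gamma$ has all the numbers $t_j=\lfloor\rho(f^j(z))\rfloor$ finite. To each $j<n$ with $t_j\ge R$ we attach the interval of integers $[j,j+Dt_j)$. Let $U$ be the union of these intervals, and let $U'$ be a maximal run of consecutive integers in $U$. For each such $j$ in $U'$ we have $\rho(f^j(z))\le Dt_j\le\#U'$. So we can apply \eqref{eq:R} to the orbit over $U'$, with no loss from the truncation. Summing over the runs gives
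\[
S_n\rho_R(z)\le K_0\,\#U .
\]
A finite family of intervals has a disjoint subfamily covering at least half of its union. For such a subfamily, $S_n\rho_R(z)\le2K_0D\sum t_j$. With $\tau=c_*/(4K_0D)$ we get
\[
e^{\tau S_n\rho_R}\le\sum\prod_{(j,t)}e^{c_*t/2}\,1_{V(j,t)} .
\]
The sum is over all families, including the empty one, of pairs $(j,t)$ with $j<n$, $t\ge R$ and disjoint intervals $[j,j+Dt)$.

Since $V(j,t)$ is $\cP_{j+Dt}$-measurable, we can apply \eqref{eq:cond} to the factors one at a time, starting from the last. The integral is therefore at most
\[
\sum\prod_{(j,t)}Ce^{-c_*t/2}\le\Big(1+\sum_{t\ge R}Ce^{-c_*t/2}\Big)^n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The surface $M$ is covered by finitely many parallelograms, each filled by parallel segments. At a boundary point we use a direction interior to the cone and transverse to the boundary. Now \eqref{eq:moment} follows from Theorem~\ref{thm:A}, Propositions~\ref{pr:nfc} and~\ref{pr:moment}, and Fubini's theorem.
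\end{proof}

\subsection{The converse}

\begin{lemma}\label{le:converse}
Let $f:M\to M$ be a $C^2$ map. If $\Leb\{S_n\rho_R>\epsilon n\}$ decays exponentially for some $R\ge0$ and some $\epsilon>0$, then $f$ satisfies \eqref{eq:R}.
\end{lemma}

\begin{proof}
Suppose that for arbitrarily large $A$ there are $z$ and $m$ with
\[
\sum_{j<m}\min\{m,\rho(f^j(z))\}\ge Am .
\]
For $z'$ in a ball of radius $e^{-Cm}$ around $z$ and $j<m$, we have $|J(f^j(z'))-J(f^j(z))|\le e^{-m}$. Hence $\rho(f^j(z'))\ge\min\{m,\rho(f^j(z))\}-1$, and so $S_m\rho_R(z')\ge(A-R-1)m$.

Take $n=\lfloor Am/2\epsilon\rfloor$. For large $A$ we have $n\ge m$, and the ball is contained in $\{S_n\rho_R>\epsilon n\}$. Its volume is at least $e^{-Cm}\ge e^{-C\epsilon n/A}$, with $C$ independent of $A$. Letting $A\to\infty$ contradicts the exponential decay.
\end{proof}

\section{The case of Viana maps}\label{sec:C}

Here we prove Theorem~\ref{thm:C}. We fill the cylinder with segments $\gamma$ of slope $\alpha/2$ and length between $1/2$ and $1$, and use only these segments. For $f\in\cU$, the function $J$ is $C^2$ close to $-2dx$. So $|J|$ is comparable to the distance to $\cC$, and \eqref{eq:esr} can equivalently be written with $\rho_R$ in place of $\Delta_\delta$.

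\subsection{Admissible curves}

As in \cite{Vi}, the graph of a function $X(\theta)$ is \emph{admissible} if $|X'|\le\alpha$ and $|X''|\le\alpha$. The next lemma is a form of \cite[Lemmas 2.1 and 2.2]{Vi}.

\begin{lemma}\label{le:adm}
For every $f\in\cU$, the iterates of $\gamma$ are admissible and \eqref{eq:nfc} holds with $c_*=1/2$. The constant $C_*$ does not depend on $f$ or $\gamma$.
\end{lemma}

\begin{proof}
The image under $\hat f$ of an admissible graph $X$ is a graph $X_1$ with
\[
d\,X_1'(d\theta)=2\pi\alpha\cos2\pi\theta-2XX',\qquad
d^2X_1''(d\theta)=-4\pi^2\alpha\sin2\pi\theta-2(X')^2-2XX''.
\]
Since $|X|<2$ and $d\ge16$, the graph $X_1$ is admissible with room to spare. Where $|\cos2\pi\theta|\ge1/\sqrt2$ we have $d|X_1'|\ge0.4\,\alpha$. Elsewhere $d^2|X_1''|\ge20\,\alpha$.

These properties persist, with slightly smaller constants, for all $f\in\cU$. So an arc of $f^j\gamma$ of length at most $1$, with $j\ge1$, splits into a bounded number of pieces. On each piece the restriction of $J$ has its first derivative, or else its second derivative, bounded away from zero. On $\gamma$ itself the first derivative is bounded away from zero. In all cases the set $\{|J|\le s\}$ has length at most $C\sqrt s$.
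\end{proof}

By Lemma~\ref{le:adm} and Proposition~\ref{pr:moment}, condition (a) implies \eqref{eq:moment}, and hence (b). By Lemma~\ref{le:converse}, (b) implies (a). Condition (c) also implies (a). Indeed $\log|J|\le C-\rho$, so for large $\epsilon$ the set $\{S_n\rho>\epsilon n\}$ lies in a deviation set of $\log|J|$, and Lemma~\ref{le:converse} applies with $R=0$.

It remains to deduce (c) and the other conclusions from (a).

\subsection{The tail of expansion}

We need the main estimate of \cite[Section 2]{Vi}, and only for the map $\hat f$. It states that there are $\chi,c,C>0$ such that, for every admissible graph $X$ over the circle,
\begin{equation}\label{eq:viana}
\Leb\Big\{\theta:\prod_{i=1}^n|2x_i|<e^{\chi n}\Big\}\le Ce^{-c\sqrt n},
\end{equation}
where $x_i$ is the second coordinate of $\hat f^i(\theta,X(\theta))$. Viana allows a discontinuity at $\theta=0$. So \eqref{eq:viana} also applies to shorter admissible graphs, which can be extended affinely in a slightly larger invariant cylinder.

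\begin{lemma}\label{le:nue}
If $\cU$ is small enough, there is a Riemannian metric on $M$ such that, for each $f\in\cU$ satisfying \eqref{eq:R}, the volume of $\{S_n\log\|Df^{-1}\|>-\chi n/10\}$ decays exponentially.
\end{lemma}

\begin{proof}
For $\beta\in\cP_j$, the arc $f^j\beta$ is admissible and has length at least $c$. Given $\eta>0$, use \eqref{eq:viana} and (U2) to choose $N$ with the following property: outside a proportion $\eta$ of $\beta$, the sum of $\log|J_{\hat f}|$ over the first $N$ iterates of $f^j(z)$ under $\hat f$ is at least $N(\log d+\chi)$.

At such points, each of the $N$ Jacobians is bounded away from zero by a constant depending only on $N$. So, after shrinking $\cU$, these points satisfy
\[
\sum_{i=1}^N\log|J(f^{j+i}(z))|\ge N(\log d+\chi/2).
\]
By Lemma~\ref{le:adm}, $\EE(\rho^2\circ f^{j+i}\mid\cP_j)\le C$, uniformly in $i$, $j$ and $f$. By the Cauchy--Schwarz inequality, the other points contribute at least $-CN\sqrt\eta$ to the mean of this sum. Fixing a small $\eta$, we obtain for all $j$
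\begin{equation}\label{eq:mean}
\EE\Big(\sum_{i=1}^N\log|J|\circ f^{j+i}\ \Big|\ \cP_j\Big)\ge N(\log d+\chi/3).
\end{equation}

Now let $f$ satisfy \eqref{eq:R}. By \eqref{eq:moment}, there is $R$ such that $S_n\rho_R\le\chi n/20$ outside a set of exponentially small volume. The function $\phi_R=\max\{\log|J|,-R\}$ is Lipschitz, and
\begin{equation}\label{eq:trunc}
\phi_R-\rho_R\le\log|J|\le\phi_R .
\end{equation}
Put $\psi_k=\sum_{i=1}^N\phi_R\circ f^{kN+i}$. By (U2) there is $m$ such that, for every $k$, the function $\psi_k$ differs by at most $\chi N/24$ from $\tilde\psi_k=\EE(\psi_k\mid\cP_{(k+m)N})$.

When $k$ runs through a residue class modulo $m$, the variables $\tilde\psi_k-\EE(\tilde\psi_k\mid\cP_{kN})$ are bounded martingale differences. Apply the Azuma--Hoeffding inequality in each class, use \eqref{eq:mean}, and integrate over the segments $\gamma$. This gives $S_n\phi_R\ge n(\log d+\chi/4)$ outside a set of exponentially small volume. By \eqref{eq:trunc},
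\[
S_n\log|J|\ge n(\log d+\chi/5)
\]
outside such a set.

Finally, take the metric $d\theta^2+s^2dx^2$ with $s$ small. Since $|2x|<4<d$, we have $\|Df\|\le de^{\chi/10}$ for all $f$ close enough to $\hat f$. In dimension two $\|Df^{-1}\|=\|Df\|/|J|$, and the lemma follows.
\end{proof}

\subsection{Towers, correlations and large deviations}

Let $f\in\cU$ satisfy \eqref{eq:R}, and put $\Lambda=\bigcap_nf^n(M)$. We use three published results.

\begin{enumerate}
\item For every nonempty open set $U\subset M$ there is $m$ with $f^m(U)=\Lambda$ \cite[Theorem C]{AV}.
\item Consider a $C^2$ non-uniformly expanding map with a non-degenerate critical set, all of whose iterates are transitive on $\Lambda$. Suppose that its tails of expansion and of slow recurrence decay exponentially. Then its absolutely continuous invariant probability is modeled by a Young tower with exponential tails, whose base has nonempty interior. Correlations of H\"older against bounded functions decay exponentially \cite[Theorem 1.1 and Sections 3--4]{Go}.
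\item For a system modeled by such a tower, the deviation sets of H\"older observables have exponentially small invariant measure \cite[Theorem 3.1 and Subsection 7.1]{CG}. If the tower is periodic, this is applied to an iterate.
\end{enumerate}

The non-degeneracy and transitivity hypotheses in (2) hold for all Viana maps \cite[Subsection 1.2]{Go}. The tail hypotheses are given by (b) and Lemma~\ref{le:nue}. In \cite{Go} the boundary of $M$ is counted as part of the singular set. An orbit can be close to it only at time $0$, which adds a term $O(e^{-\epsilon n})$ to the tails. This proves the assertions on towers and correlations.

We now pass from $\mu$ to Lebesgue measure. The density of $\mu$ is bounded away from zero on the base of the tower \cite{Yo}, hence on some open set $U$. By (1), there is $m$ with $f^m(U)=f^m(M)=\Lambda$. Since $f^m$ is Lipschitz, every Borel set $A\subset\Lambda$ satisfies
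\[
\Leb(A)\le C\Leb(U\cap f^{-m}A)\le C\mu(A).
\]
Next, $\Leb\{|J|<s\}\le Cs$, and the set $\{|J|\ge s\}$ is covered by $Cs^{-2}$ balls on each of which $f$ is injective and $|J|\ge s/2$. So $\Leb(f^{-1}A)\le Cs+Cs^{-3}\Leb(A)$, which gives $\Leb(f^{-1}A)\le C\Leb(A)^{1/4}$. Altogether, for every Borel set $A\subset M$,
\[
\Leb(f^{-m}A)\le C\mu(A)^{4^{-m}}.
\]

Let $\varphi$ be bounded and $n$ large. The set where $S_n\varphi/n$ deviates by more than $\epsilon$ is contained in the preimage under $f^m$ of the set where it deviates by more than $\epsilon/2$. So (3) gives \eqref{eq:ld} for H\"older $\varphi$, and uniform approximation gives it for continuous $\varphi$.

Finally, $\int\phi_R\,d\mu$ converges to the finite number $\int\log|J|\,d\mu$ as $R\to\infty$. Condition (c) therefore follows from \eqref{eq:trunc}, from \eqref{eq:moment}, and from \eqref{eq:ld} applied to $\phi_R$ with $R$ large. This completes the proof of Theorem~\ref{thm:C}, and with it the proof of Corollary~\ref{cor:D}.\qed

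\end{document}
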